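\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\Mp}{\mathsf M}
\newcommand{\Sh}{\mathsf T}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\pair}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\one}{\mathbf1}
\title{\bfseries Maximal Growth at the Stein--Tomas Exponent\\ on Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
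\begin{document}
\maketitle
\begin{abstract}
On a closed Riemannian manifold of dimension $n$, the Stein--Tomas inequality takes the form of Sogge's bound for spectral clusters in $L^q$, $q=2(n+1)/(n-1)$. We determine when this critical bound is saturated by clusters whose width tends to zero. This happens exactly when the sup-norm bound is saturated, or some closed geodesic is linearly stable, or some closed geodesic is \emph{refocusing}. The last condition means that the Jacobi fields vanishing at one of its points are bounded and all vanish again after a number of periods. For $2<p<q$, saturation is equivalent to the existence of a stable closed geodesic. No assumption is made on curvature or dimension. Refocusing is visible only at the critical exponent: we exhibit a real-analytic torus on which the $L^6$ bound is saturated while the bound improves for every other $p>2$. The main tool is an inverse Stein--Tomas inequality valid on every closed manifold.
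\end{abstract}
\medskip
\noindent\textbf{Keywords.} Stein--Tomas inequality; spectral clusters; eigenfunction growth; wave packets; closed geodesics.\par
\medskip
\noindent\textbf{2020 Mathematics Subject Classification.} Primary 58J50, 42B37; Secondary 35P20, 42B10, 53C22.

\section{Introduction}
\subsection{Why the endpoint needs its own criterion}
The Stein--Tomas theorem \cite{tomas,stein} bounds the Fourier extension operator from $L^2(\mathbb S^{n-1})$ to $L^q(\RR^n)$, where throughout
\[
 q=\frac{2(n+1)}{n-1}.
\]
For $n=3$, Shahmurov and Shahmurov \cite{source} replaced $L^2$ by an angular Besov space. They deduced an inverse statement: if the extension is large, then a definite share of the energy lies in one dyadic range of angular momenta. They also asked how much of this endpoint theory persists on curved spaces and for perturbed phases. We prove an inverse statement on arbitrary closed manifolds. We then use it to decide on which manifolds the endpoint bound improves.

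Let $M$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$, and let $P=\sqrt{-\Delta}$. A \emph{cluster} of frequency $\lambda$ and width $\varepsilon\le1$ is a function $u$ with $\norm u_2\le1$ and $P$-spectrum in $[\lambda,\lambda+\varepsilon]$. The frequency $\lambda$ is always large. Sogge \cite{sogge88} proved
\begin{equation}\label{eq:sogge}
 \norm u_p\le C\lambda^{\sigma(p)},\qquad
 \sigma(p)=\begin{cases}\frac{n-1}2\bigl(\frac12-\frac1p\bigr),&2\le p\le q,\\[2pt]
 \frac{n-1}2-\frac np,&q\le p\le\infty.\end{cases}
\end{equation}
The case $p=q$, where $\sigma(q)=1/q$, is the analogue of the Stein--Tomas inequality.

For width one, \eqref{eq:sogge} is sharp on every manifold. Global geometry matters once the width shrinks. We say that $M$ has \emph{maximal growth at $p$} if there are $c>0$ and clusters $u_k$ with
\[
 \lambda_k\to\infty,\qquad\varepsilon_k\to0,\qquad \norm{u_k}_p\ge c\lambda_k^{\sigma(p)}.
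\]
If this fails, then in particular all normalized eigenfunctions satisfy $\norm{e_\lambda}_p=o(\lambda^{\sigma(p)})$.

On the round sphere, zonal harmonics saturate \eqref{eq:sogge} for $p\ge q$ and Gaussian beams do so for $p\le q$. At $p=q$, so does a wave concentrated in a tube of length $r$ and radius $(r/\lambda)^{1/2}$, for any $r$ between $\lambda^{-1}$ and $1$. The intermediate tubes are invisible at every other exponent. A criterion for $p=q$ must control all of them at once.

\subsection{Relation to earlier restriction and spectral theory}
For $p>q$, the subject goes back to Sogge and Zelditch \cite{sz02}. Maximal growth in $L^\infty$ requires a point $x$ at which the directions of geodesic loops form a set of positive measure in $S_xM$ \cite{sz02,stz}. Real-analytic metrics are treated in \cite{sz16}. Galkowski \cite{galkowski} and Canzani--Galkowski \cite{cg} obtained finer results by means of defect measures and geodesic beams.

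For $p<q$, Bourgain \cite{bourgain09}, Sogge \cite{sogge11} and Blair--Sogge \cite{bs17} related large norms to concentration near geodesics. See Gao--Wu--Xi \cite{gwx} and Blair \cite{blair} for recent work on these Kakeya--Nikodym norms. Quasimodes on stable closed geodesics are classical \cite{ralston}.

At $p=q$, improvements are known under additional hypotheses. These include nonpositive curvature \cite{sogge17,bs19,hs}, equidistribution of the eigenfunctions \cite{hr,sogge16}, and arithmetic structure \cite{houhuang}. We know of no earlier necessary and sufficient condition. Euclidean inverse theorems at this exponent appear in \cite{bv,fls}, and Jao \cite{jao} treats Schr\"odinger operators with potentials.

The closest earlier argument is that of Sogge \cite{sogge17}. It combines the Lorentz estimate of Bak and Seeger \cite{bakseeger}, a weak-type argument of Bourgain \cite{bourgain91}, and subcritical Kakeya--Nikodym bounds. We use the same three ingredients, but apply the last one at a scale selected by the function. Our treatment of returning geodesics follows the spirit of \cite{sz02,stz,cg}.

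\subsection{Main results and their meaning}
\begin{definition}\label{def:geodesics}
Let $\gamma:\RR\to M$ be a closed unit-speed geodesic of least period $\ell$. We call $\gamma$
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{stable} if every normal Jacobi field along $\gamma$ is bounded on $\RR$;
\item \emph{refocusing} if there are $s\in\RR$ and an integer $m\ge1$ such that every normal Jacobi field with $J(s)=0$ is bounded on $\RR$ and satisfies $J(s+m\ell)=0$.
\end{enumerate}
\end{definition}
Let $A:J\mapsto J(\cdot+\ell)$ be the linearized Poincar\'e map, and let $V=\{J:J(s)=0\}$. Stability says that the powers $A^j$, $j\in\ZZ$, are bounded. Refocusing says that $A^mV=V$ and that the powers of $A^m|_V$ are bounded.

\begin{theorem}\label{thm:main}
Let $M$ be a closed Riemannian manifold of dimension $n\ge2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $M$ has maximal growth at $q$ if and only if it has a stable closed geodesic, or a refocusing closed geodesic, or maximal growth at $\infty$.
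\item For $2<p<q$, $M$ has maximal growth at $p$ if and only if it has a stable closed geodesic.
\end{enumerate}
\end{theorem}
For $q<p<\infty$, maximal growth at $p$ is equivalent to maximal growth at $\infty$, by interpolation and Bernstein's inequality. So the theorem reduces the problem for every $p$ to the sup-norm problem and to the Jacobi equation along closed geodesics. On a surface, the first two alternatives in (a) merge into one condition: some closed geodesic carries a nontrivial bounded normal Jacobi field with a zero.

The second alternative cannot be omitted.
\begin{theorem}\label{thm:torus}
There is a real-analytic metric on the two-dimensional torus that has maximal growth at $p=6$ and at no other $p\in(2,\infty]$.
\end{theorem}

To state the inverse inequality, fix a smooth $b:[0,\infty)\to[0,1]$ that equals one on $[0,\frac12]$ and is supported in $[0,1)$. For $x\in M$, $\xi\in T_x^*M$ and small $w>0$, put
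\[
 \phi_{w,x,\xi}(\exp_xv)=w^{-n/2}b(|v|/w)e^{i\xi\cdot v},\qquad
 [u]_w=w^{-1/2}\sup_{x,\xi}|\pair u{\phi_{w,x,\xi}}|.
\]
For a cluster of frequency $\lambda$, set
\[
 [u]=\lambda^{-\frac{n-1}2}\norm u_\infty+\sup_{0<w\le\lambda^{-1/2}}[u]_w .
\]
The width $w$ corresponds to the tube of length $r=\lambda w^2$.

\begin{theorem}\label{thm:inverse}
There is $\beta=\beta(n)>0$ such that on every closed manifold $M$, all clusters of width one satisfy
\begin{equation}\label{eq:inverse}
 \boxed{\quad\norm u_q\le C_M\,\lambda^{1/q}\,[u]^\beta.\quad}
\end{equation}
\end{theorem}

Theorem~\ref{thm:main} gives improved bounds in situations where the curvature may be positive.
\begin{corollary}\label{cor:examples}
Normalized eigenfunctions satisfy $\norm{e_\lambda}_p=o(\lambda^{\sigma(p)})$ for every $2<p\le\infty$ in each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The loop directions at each point have measure zero, and the linearized Poincar\'e map of each closed geodesic has an eigenvalue off the unit circle.
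\item $M$ is a Riemannian product of two closed manifolds of positive dimension.
\end{enumerate}
\end{corollary}
\begin{proof}
If $\gamma$ is stable or refocusing, all eigenvalues of $A$ have modulus one. In the refocusing case this holds because $V$ is Lagrangian, so $A^m$ acts on the quotient by $V$ as the inverse transpose of $A^m|_V$. Thus (a) follows from Theorem~\ref{thm:main} and \cite{sz02,stz}.

In a product, every geodesic has a parallel unit normal field $e$ with $R(e,\gamma')\gamma'=0$. The Jacobi field $(t-s)e$ is unbounded and vanishes only at $s$. So no closed geodesic is stable or refocusing. The same field shows that $d\exp_x$ has rank at least two everywhere. Hence $\exp_x^{-1}(x)$ lies in a countable union of submanifolds of codimension two, and the loop directions have measure zero.
\end{proof}

\subsection{Organization of the proof}
Section~\ref{sec:tools} records the known estimates that we use. Section~\ref{sec:inverse} proves Theorem~\ref{thm:inverse}. A large critical norm selects a level set, the level set selects a ball, and on that ball the rescaled function saturates a subcritical bound.

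Section~\ref{sec:returns} shows that a packet correlating with a narrow cluster must return to itself at a positive density of times. This forces one of the two conditions of Definition~\ref{def:geodesics}. Section~\ref{sec:converse} constructs saturating clusters from those conditions, and Section~\ref{sec:torus} gives the example.

\section{Spectral kernels and wave packets}\label{sec:tools}
We write $d$ for the distance on $M$, and also for a fixed Riemannian distance on $S^*M$. The geodesic flow is $\Phi_t$. Fix $\delta>0$ much smaller than the injectivity radius. Fix $\chi_0,\chi\in\cS(\RR)$ such that $\chi_0\ge0$ is even and
\[
 \chi_0\ge1\text{ on }[-1,1],\quad \supp\widehat\chi_0\subset(-\delta,\delta),\qquad
 \chi(0)=1,\quad\supp\widehat\chi\subset(\delta/2,\delta).
\]

\begin{lemma}\label{lem:kernel}
Let $\varphi\in\cS(\RR)$ with $\supp\widehat\varphi\subset(-\delta,\delta)$, and let $u$ be a cluster of width one.
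\begin{enumerate}[label=\textup{(\alph*)}]
\item For $d(x,y)\ge\lambda^{-1}$, the kernel of $\varphi(\lambda-P)$ is
\[
 \lambda^{\frac{n-1}2}\sum_\pm a_\pm(x,y,\lambda)e^{\pm i\lambda d(x,y)}+O(\lambda^{-\infty}),\qquad
 |\nabla^ka_\pm|\le C_k\,d(x,y)^{-\frac{n-1}2-k},
\]
with $a_\pm=0$ for $d(x,y)\ge2\delta$. For $\varphi=\chi$ the formula holds for all $x,y$, with $a_-=0$, and with $a_+=0$ for $d(x,y)\le\delta/4$.
\item If $B,B'$ are balls of radius $r\ge\lambda^{-1}$, then $\norm u_{L^2(B)}\lesssim r^{1/2}$ and $\norm{\one_B\varphi(\lambda-P)\one_{B'}}_{2\to2}\lesssim r$.
\item $\norm u_{L^{q,2}}\lesssim\lambda^{1/q}$ and $\norm{\varphi(\lambda-P)}_{q'\to q}\lesssim\lambda^{2/q}$.
\end{enumerate}
\end{lemma}
Part (a) is the standard parametrix \cite{soggebook,hangzhou}. The bounds for $u$ in (b) and (c) are in \cite{sogge16} and \cite{bakseeger}. The operator bounds follow from them by summing over unit spectral windows. Part (b) and \eqref{eq:sogge} give $[u]\lesssim1$.

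\begin{lemma}[Blair--Sogge \cite{bs17}]\label{lem:BS}
Let $2(n+2)/n<p<q$. There is $\kappa=\kappa(n,p)>0$ such that for all $f\in L^2(M)$,
\[
 \norm{\chi(\lambda-P)f}_p\le C_M\lambda^{\sigma(p)}\norm f_2^{1-\kappa}
 \Bigl(\sup_{\mathcal T}\norm f_{L^2(\mathcal T)}\Bigr)^{\kappa}.
\]
Here $\mathcal T$ ranges over the $\lambda^{-1/2}$-neighborhoods of unit geodesic segments.
\end{lemma}
We fix one such exponent $p=p_0$, depending only on $n$.

Let $h>0$ be small and $z=(x,\omega)\in S^*M$. Choose an orthonormal frame at $x$ whose first vector is $\omega$. The \emph{wave packet} at $z$ with \emph{profile} $f\in\cS(\RR^n)$ is
\[
 g_z^f(\exp_xv)=h^{-n/4}\,b(|v|/\delta)\,f(h^{-1/2}v)\,e^{i\omega\cdot v/h}.
\]
Transport the frame in parallel along the geodesic through $z$. Let $A_t$ be the symplectic matrix sending $(J(0),J'(0))$ to $(J(t),J'(t))$ for normal Jacobi fields $J$.

For $B\in Sp(2n-2,\RR)$, let $\Mp(B)$ be the metaplectic operator, defined up to a phase, acting on the last $n-1$ variables of $L^2(\RR^n)$. Let $\Sh(\zeta)$ be the phase-space translation by $\zeta\in\RR^{2n}$.

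\begin{lemma}\label{lem:propagation}
Let $f,f'$ range over a bounded subset of $\cS(\RR^n)$, and let $|t|\le T$. The following hold uniformly.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $e^{-itP}g_z^f=g_{\Phi_tz}^{f_t}+O_{C^\infty}(h^\infty)$, where $f_t=e^{i\vartheta}\Mp(A_t)f+O_\cS(h^{1/2})$ for some real $\vartheta$.
\item $|\langle e^{-itP}g_z^f,g_{z'}^{f'}\rangle|\le C_{T,K}\bigl(1+h^{-1/2}d(\Phi_tz,z')\bigr)^{-K}$ for every $K$.
\item If $d(z,z')=O(h^{1/2})$ and the frames agree to the same order, then
\[
 |\langle g_z^f,g_{z'}^{f'}\rangle|=|\pair f{\Sh(\zeta)f'}|+O(h^{1/2}),
\]
where $\zeta=h^{-1/2}(z'-z)$ in normal coordinates at $x$.
\end{enumerate}
Each estimate involves only finitely many seminorms of the profiles.
\end{lemma}
Part (a) is the propagation theorem for coherent states \cite{cr,pu}, applied to the Hamiltonian $|\xi|$. Its linearized flow is the identity in the longitudinal variables, by homogeneity, and $A_t$ in the others. Part (b) follows from (a) by integration by parts, and (c) is a change of variables.

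\begin{lemma}\label{lem:window}
There is a Schwartz seminorm $\norm\cdot_*$ such that, for $h\asymp\lambda^{-1}$ and $\psi\in L^2(M)$,
\[
 |\langle\psi,g_z^f\rangle|\le C\norm f_*\,\lambda^{-1/4}[\psi]_{\lambda^{-1/2}}.
\]
\end{lemma}
\begin{proof}
Put $w=\lambda^{-1/2}$, and cut $g_z^f$ by a partition of unity subordinate to balls $B(x_i,w/2)$. The derivatives of the phase are $O(w^{-2})$. So in normal coordinates at $x_i$, the $i$th piece is $w^{-n/2}e^{i\xi_i\cdot v}F_i(v/w)$, with $\sum_i\norm{F_i}_{C^{n+1}}\lesssim\norm f_*$. Since $F_i=b(|\cdot|)F_i$, Fourier inversion writes this piece as a superposition of functions $\phi_{w,x_i,\xi}$ of total weight $O(\norm{F_i}_{C^{n+1}})$.
\end{proof}

\begin{lemma}\label{lem:spread}
For $f\in\cS(\RR^n)$ and $B\in Sp(2n-2,\RR)$,
\[
 |\pair{\Mp(B)f}{\Sh(\zeta)f}|\le C_f\norm B^{-1/2}(1+|\zeta_1|)^{-2},
\]
where $\zeta_1$ is the shift in the first position variable.
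\end{lemma}
\begin{proof}
Write $B=K_1DK_2$, with $K_1,K_2$ in the maximal compact subgroup and $D$ induced by a diagonal dilation with entries $d_i>0$. The operators $\Mp(K_i)^{\pm1}$ keep $f$ in a bounded subset of $\cS$. Conjugating $\Sh(\zeta)$ by them does not change $\zeta_1$. For the dilation, taking absolute values inside the integral gives the bound $C(1+|\zeta_1|)^{-2}\prod_i\min(d_i,d_i^{-1})^{1/2}$.
\end{proof}

\section{The inverse inequality}\label{sec:inverse}
\subsection{A single scale}
We first restate the subcritical theory in terms of packets.

\begin{proposition}\label{prop:onescale}
There is $\kappa_1=\kappa_1(n)>0$ with the following property. On every closed manifold, if $\norm\psi_2+\lambda^{-1}\norm{(\Delta+\lambda^2)\psi}_2\le1$, then
\[
 \norm\psi_{p_0}\le C_M\lambda^{\sigma(p_0)}W^{\kappa_1},\qquad
 W=\min\bigl\{1,\ [\psi]_{\lambda^{-1/2}}+\lambda^{-1}\bigr\}.
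\]
\end{proposition}
\begin{proof}
For $\mu\in\RR$ put $f_\mu=\overline\chi(\mu-P)\psi$. We claim that, for $|\mu-\lambda|\le\lambda/2$ and every $\mu^{-1/2}$-tube $\mathcal T$,
\begin{equation}\label{eq:tubeclaim}
 \norm{f_\mu}_{L^2(\mathcal T)}\lesssim W^{c},\qquad c=c(n)>0.
\end{equation}
We may assume $W<1$. Write $\chi(\mu-P)$ as an integral of the operators $e^{-itP}$ with $|t|\le\delta$. Lemmas~\ref{lem:propagation}(a) and \ref{lem:window} then give, for packets with $h=1/\mu$,
\begin{equation}\label{eq:fmu}
 |\langle f_\mu,g_z^f\rangle|\lesssim\norm f_{**}\,\lambda^{-1/4}W,
\end{equation}
where $\norm\cdot_{**}$ is a fixed Schwartz seminorm.

Choose $O(\lambda^{1/2})$ nonnegative bump functions $\eta_i$, adapted to boundedly overlapping balls of radius $\asymp\lambda^{-1/2}$, with $\sum\eta_i\ge1$ on $\mathcal T$. Put $G=\sum_i\eta_if_\mu$. Then $\norm G_2\lesssim1$ and $\norm G_1\lesssim\lambda^{-(n-1)/4}$. Also
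\[
 \norm{f_\mu}_{L^2(\mathcal T)}^4\le\pair{f_\mu}G^2\le\norm{\chi(\mu-P)G}_2^2=\pair{|\chi|^2(\mu-P)G}G.
\]
Let $K$ be the kernel of $|\chi|^2(\mu-P)$, and let $\lambda^{-1/2}\le s\le1$. Sort the bumps into boundedly overlapping groups of diameter $O(s)$. By Lemma~\ref{lem:kernel}(b), pairs of groups within distance $s$ of each other contribute $O(s)$.

Now let $x$ be at distance at least $s$ from $\supp\eta_i$. By Lemma~\ref{lem:kernel}(a), up to a negligible error, $\overline{K(x,\cdot)}\eta_i$ is $\lambda^{(n-1)/2}\lambda^{-n/4}$ times a sum of two packets whose profiles satisfy $\norm f_{**}\lesssim s^{-C}$. By \eqref{eq:fmu}, the distant pairs contribute at most a constant times
\[
 \lambda^{1/2}\cdot\lambda^{\frac{n-1}2-\frac n4}\cdot s^{-C}\lambda^{-1/4}W\cdot\norm G_1\lesssim s^{-C}W.
\]
Taking $s$ to be a small positive power of $W$ proves \eqref{eq:tubeclaim}.

Next, $\psi=\norm\chi_2^{-2}\int_\RR\chi(\mu-P)f_\mu\,d\mu$. Let $1\le L\le\lambda/2$. By Lemma~\ref{lem:BS} and \eqref{eq:tubeclaim}, the range $|\mu-\lambda|\le L$ contributes $O(L\lambda^{\sigma(p_0)}W^{c\kappa})$ in $L^{p_0}$.

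The rest is $m(P)\psi$, where $0\le m\le1$ and $m(\tau)\lesssim L^{-2}$ for $|\tau-\lambda|\le L/2$. Apply \eqref{eq:sogge} on unit windows and sum by Cauchy--Schwarz, using $\norm{(P^2-\lambda^2)\psi}_2\le\lambda$. This gives $\norm{m(P)\psi}_{p_0}\lesssim L^{-1/2}\lambda^{\sigma(p_0)}$. Finally take $L$ to be a small negative power of $W$.
\end{proof}

\subsection{A level set and a ball}
Let $u\ne0$ be a cluster of width one. Choose $\alpha>0$ that maximizes $\alpha^q|\{|u|>\alpha\}|$ up to a factor of two. Put
\[
 X=\{|u|>\alpha\},\qquad \tau=\lambda^{-1}\alpha^q|X|\lesssim1.
\]
Since $\norm u_q^q\lesssim\norm u_{L^{q,2}}^2\norm u_{L^{q,\infty}}^{q-2}$, Lemma~\ref{lem:kernel}(c) gives
\begin{equation}\label{eq:tau}
 \lambda^{-1}\norm u_q^q\lesssim\tau^{1-2/q}.
\end{equation}
Define $r_0$ by $\alpha=(\lambda/r_0)^{(n-1)/4}$. Using $\norm u_2\le1$ and $\alpha\le\norm u_\infty$, we get
\begin{equation}\label{eq:r0}
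 \alpha^2|X|=\tau r_0\le1,\qquad(\lambda r_0)^{-1}\le[u]^{4/(n-1)}.
\end{equation}

\begin{lemma}\label{lem:ball}
There is a constant $L_0$ such that $r=L_0r_0$ satisfies $\lambda r\ge1$, and such that $|X\cap B(x,r)|\gtrsim\tau^{(n-1)/2}|X|$ for some $x\in M$.
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{eq:r0} and $[u]\lesssim1$. For $G=\one_Xu/|u|$ we have
\[
 \alpha^2|X|^2\le|\pair uG|^2\le\pair{\chi_0(\lambda-P)G}G.
\]
Partition $M$ into cells $Q$ of diameter at most $r$, each within distance $r$ of boundedly many others. Between cells at distance at least $r$, the kernel is $O(L_0^{-(n-1)/2}\alpha^2)$. For large $L_0$, these pairs contribute at most half of the left side. For the other pairs, Lemma~\ref{lem:kernel}(c) gives
\[
 \alpha^2|X|^2\lesssim\lambda^{2/q}\sum_Q|X\cap Q|^{2/q'}\le\lambda^{2/q}|X|\max_Q|X\cap Q|^{1-2/q}.
\]
Now use $\alpha^2\lambda^{-2/q}=(\tau/|X|)^{2/q}$ and $2/(q-2)=(n-1)/2$.
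\end{proof}

\subsection{Assembly}
We would like to apply Proposition~\ref{prop:onescale} to the rescaled ball, but its constant depends on the metric. We avoid this difficulty by placing a whole sequence of rescaled balls inside one manifold.

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Let $u_k\neq0$ be clusters with $[u_k]\to0$. We show that along a subsequence
\begin{equation}\label{eq:goal}
 \tau_k\le C[u_k]^{\beta_1},\qquad\beta_1=\beta_1(n)>0,
\end{equation}
where $C$ may depend on the subsequence. This suffices. Indeed, put $\beta=\beta_1(1-2/q)/q$. If \eqref{eq:inverse} failed, there would be clusters with $\lambda_k^{-1/q}\norm{u_k}_q\ge k[u_k]^\beta$. They satisfy $[u_k]\to0$ by \eqref{eq:sogge}, and they contradict \eqref{eq:tau} and \eqref{eq:goal}.

Let $r_k$ and $x_k$ be given by Lemma~\ref{lem:ball}. We omit the index $k$ where possible. Exponents denoted by $C$ depend only on $n$.

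\smallskip\noindent\emph{Radii bounded below.}
Suppose that $r_k$ is bounded below along a subsequence. Since $1/p_0>\sigma(p_0)$,
\[
 \norm u_{p_0}\ge\alpha|X|^{1/p_0}=\tau^{1/p_0}r_0^{1/p_0-\sigma(p_0)}\lambda^{\sigma(p_0)}\gtrsim\tau^{1/p_0}\lambda^{\sigma(p_0)}.
\]
Proposition~\ref{prop:onescale} on $M$ and \eqref{eq:r0} give $\tau^{1/p_0}\lesssim\bigl([u]+\tau^{-1}[u]^{4/(n-1)}\bigr)^{\kappa_1}$. This implies \eqref{eq:goal}.

\smallskip\noindent\emph{Radii tending to zero.}
Pass to a subsequence with $r_k\le2^{-k^2}$ and $[u_k]\le2^{-k^2}$, and start at a large value of $k$. Let $\mathfrak g_k$ be $r^{-2}$ times the pullback of the metric under $y\mapsto\exp_x(ry)$, on $|y|<5$. It differs from the Euclidean metric $\mathfrak e$ by $O_j(r^2)$ in each $C^j$ norm.

Take $\zeta\in C_c^\infty(\{|y|<2\})$ equal to one on $|y|\le1$, and put
\[
 \rho=\lambda r,\qquad\psi(y)=r^{\frac{n-1}2}\zeta(y)\,u(\exp_x(ry)).
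\]
Apply Lemma~\ref{lem:kernel}(b) to $u$ and to $\lambda^{-1}(\Delta+\lambda^2)u$, and use Caccioppoli's inequality for the gradient of $u$. This gives the first bound below, and Lemma~\ref{lem:ball} gives the second:
\begin{equation}\label{eq:psi}
 \norm\psi_2+\rho^{-1}\norm{(\Delta_{\mathfrak g_k}+\rho^2)\psi}_2\lesssim1,\qquad
 \norm\psi_{p_0}\gtrsim\tau^C\rho^{\sigma(p_0)}.
\end{equation}

In a fixed flat torus, choose disjoint balls $B(y_k,5a_k)$ with $y_k=2^{-k}e_1$ and $a_k=2^{-k}/100$. Let $\zeta_1\in C_c^\infty(\{|y|<5\})$ take values in $[0,1]$ and equal one on $|y|\le4$. Define the metric coefficients
\[
 \widetilde{\mathfrak g}(y)=\mathfrak e+\sum_k\bigl(\zeta_1\,(\mathfrak g_k-\mathfrak e)\bigr)\Bigl(\frac{y-y_k}{a_k}\Bigr).
\]
The $k$th term has $C^j$ norm $O_j(a_k^{-j}r_k^2)$. So $\widetilde{\mathfrak g}$ is a single smooth metric on the torus.

Put $\Lambda=\rho/a$ and $\widetilde\psi(y)=a^{1-n/2}\psi((y-y_k)/a)$. By \eqref{eq:psi}, a fixed multiple of $\widetilde\psi$ satisfies the hypothesis of Proposition~\ref{prop:onescale} for $\widetilde{\mathfrak g}$ at frequency $\Lambda$, and
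\[
 \norm{\widetilde\psi}_{p_0}\gtrsim a^C\tau^C\Lambda^{\sigma(p_0)}.
\]

The ball $B(y_k,4a)$ is homothetic to $B(x,4r)\subset M$. Under this homothety the width $\Lambda^{-1/2}$ corresponds to
\[
 w=r(\rho a)^{-1/2}=\bigl(r/(\lambda a)\bigr)^{1/2}.
\]
We have $w\le\lambda^{-1/2}$ because $r\le a$. We have $w\le r/10$ because $\rho a\to\infty$, by \eqref{eq:r0}. Hence every test function of width $\Lambda^{-1/2}$ that meets $\supp\widetilde\psi$ corresponds to some $\phi_{w,x',\xi}$ on $M$. The cutoff $\zeta$ is smooth at scale $w$, so it is removed by Fourier inversion as in Lemma~\ref{lem:window}. Therefore
\[
 [\widetilde\psi]_{\Lambda^{-1/2}}\lesssim\Lambda^{1/4}\,a\,(w/r)^{1/2}\,[u]_w\le a^{1/2}[u].
\]
Proposition~\ref{prop:onescale} on the fixed torus, together with \eqref{eq:r0}, now yields
\[
 \tau_k^C\lesssim a_k^{-C}\bigl([u_k]+[u_k]^{4/(n-1)}\bigr)^{\kappa_1}.
\]
Since $[u_k]\le2^{-k^2}$, the factor $a_k^{-C}$ is bounded by a constant times any fixed negative power of $[u_k]$. This proves \eqref{eq:goal}.
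\end{proof}

\section{Returns of a wave packet}\label{sec:returns}
\begin{proposition}\label{prop:returns}
Let $u_k$ be clusters with $\lambda_k\to\infty$ and $\varepsilon_k\to0$. Suppose that $[u_k]_{w_k}\ge c>0$, where $w_k\le\lambda_k^{-1/2}$ and $\lambda_kw_k\to\infty$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $w_k\lambda_k^{1/2}$ is bounded below, then $M$ has a stable closed geodesic.
\item If $w_k\lambda_k^{1/2}\to0$, then $M$ has a refocusing closed geodesic.
\end{enumerate}
\end{proposition}
We again omit the index $k$, and we put
\[
 h=\lambda^{-1},\qquad\theta=(\lambda w)^{-1},\qquad N=(\theta h^{-1/2})^{n-1}.
\]
Then $\theta\ge h^{1/2}$ and $\theta\to0$. The number $N$ is bounded in case (a) and tends to infinity in case (b).

\subsection{Splitting into directions}
\begin{lemma}\label{lem:bush}
There are constants $R,c'>0$ such that, for large $k$, the following exist:
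\begin{itemize}
\item a function $v$ with $\norm v_2\le2$ and spectrum in $[\lambda,\lambda+\varepsilon]$;
\item a point $x$, and $h^{1/2}$-separated points $z_\nu=(x,\omega_\nu)$ in a cap of radius $R\theta$ in $S_x^*M$;
\item wave packets $g_\nu$ at $z_\nu$, with profiles in a fixed bounded subset of $\cS$.
\end{itemize}
They satisfy
\begin{equation}\label{eq:F}
 |\pair vF|\ge c',\qquad F=N^{-1/2}h^{-1/4}\sum_\nu g_\nu .
\end{equation}
\end{lemma}
\begin{proof}
Choose $\phi=\phi_{w,x,\xi}$ with $w^{-1/2}|\pair u\phi|\ge c/2$. Since $\varepsilon\to0$, we can write $u=\overline\chi(\lambda-P)\widetilde u$, where $\widetilde u$ has the same spectrum and $\norm{\widetilde u}_2\le2$. Then $\pair u\phi=\pair{\widetilde u}{\chi(\lambda-P)\phi}$.

For $\delta/8\le d(x,y)\le4\delta$, let $\omega_y$ be the initial direction of the minimizing geodesic from $x$ to $y$. Then
\[
 d(y,\exp_xv')=d(y,x)-\omega_y\cdot v'+O(|v'|^2)
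\]
with a smooth remainder. Since $\lambda w^2\le1$, Lemma~\ref{lem:kernel}(a) and integration by parts give
\[
 w^{-1/2}\chi(\lambda-P)\phi(y)=\theta^{-\frac{n-1}2}e^{i\lambda d(x,y)}a(y)+O(h^\infty).
\]
Here $a$ is supported in that annulus, and
\[
 |\nabla^ja(y)|\le C_{j,K}\,\theta^{-j}\bigl(1+\theta^{-1}|\omega_y-\xi/\lambda|\bigr)^{-K}.
\]
Cut this function by a product partition of unity at scale $h^{1/2}$ in the polar coordinates $(d(x,y),\omega_y)$. The pieces with $|\omega_y-\xi/\lambda|\ge R\theta/2$ have total $L^2$ norm $O(R^{-1})$. We discard them, with $R$ fixed and large.

Each remaining piece is $\theta^{-(n-1)/2}h^{n/4}$ times a packet at a point $\Phi_s(x,\omega_\nu)$. The profiles are bounded because $\theta\ge h^{1/2}$. There are $O(h^{-1/2})$ values of the radius $s$. So one of them carries a fraction $\gtrsim h^{1/2}$ of the pairing with $\widetilde u$. Note that
\[
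 h^{-1/2}\theta^{-\frac{n-1}2}h^{n/4}=N^{-1/2}h^{-1/4}.
\]
Finally put $v=e^{isP}\widetilde u$, and move the packets back to $(x,\omega_\nu)$ by Lemma~\ref{lem:propagation}(a).
\end{proof}

There are $O(N)$ indices $\nu$. For a set $D$ of indices, let $F_D$ be the corresponding part of $F$. The map $(t,\omega)\mapsto\Phi_t(x,\omega)$ is bi-Lipschitz for $|t|\le\delta$. Hence, for every $z'\in S^*M$,
\begin{equation}\label{eq:schur}
 \sum_\nu\int_{-\delta}^\delta\bigl(1+h^{-1/2}d(\Phi_tz_\nu,z')\bigr)^{-2n}dt\lesssim h^{1/2}.
\end{equation}
Write $\chi_0(\mu-P)$ as an integral over $|t|\le\delta$, and apply Lemma~\ref{lem:propagation}(b) and \eqref{eq:schur}. Uniformly in $\mu\in\RR$, we obtain
\begin{equation}\label{eq:bessel}
 \norm{\one_{[\mu,\mu+1]}(P)F_D}_2^2\le\pair{\chi_0(\mu-P)F_D}{F_D}\lesssim\frac{\#D}N.
\end{equation}

\subsection{The contribution of each return}
Pass to a subsequence along which the caps converge to a point $z\in S^*M$. Let $\ell$ be the least period of $z$. If $z$ is not periodic, only the term $j=0$ occurs below.

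Fix $T\ge1$. For large $k$ we have $\varepsilon\le1/T$, so \eqref{eq:F} gives
\[
 \frac{c'^2}4\le\pair{\chi_0(T(\lambda-P))F}F=\frac1{2\pi T}\int\widehat\chi_0(t/T)e^{it\lambda}\pair{e^{-itP}F}F\,dt.
\]
Let $\varphi\in C_c^\infty(-\delta,\delta)$ be even and equal to one near zero. Define
\[
 \Gamma_j=\int\varphi(t-j\ell)\,\widehat\chi_0(t/T)e^{it\lambda}\pair{e^{-itP}F}F\,dt.
\]
By Lemma~\ref{lem:propagation}(b), times away from $\ell\ZZ$ contribute $O(h^\infty)$. Therefore
\begin{equation}\label{eq:cesaro}
 c'^2\le\frac CT\sum_{|j|\le T}\limsup_{k\to\infty}|\Gamma_j|.
\end{equation}

Constants denoted by $C$ must now be independent of $j$ and $T$; we write $C_T$ otherwise. We have $\Gamma_j=\pair{m_j(\lambda-P)F}F$, where $|m_j(\tau)|\le C(1+\tau^2)^{-1}$. Summing \eqref{eq:bessel} over unit windows gives
\begin{equation}\label{eq:partial}
 |\pair{m_j(\lambda-P)F_D}F|\le C(\#D/N)^{1/2}.
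\end{equation}
In particular $|\Gamma_0|\le C$. Letting $T\to\infty$ in \eqref{eq:cesaro}, we see that $z$ must be periodic.

Let $\gamma$ be the corresponding closed geodesic, based at $z$. Under the usual identification of $T_zS^*M$ modulo the flow direction with the normal Jacobi fields, $d\Phi_\ell$ becomes $A$. The tangent space to the fiber becomes $V=\{J:J(0)=0\}$. Note also that $|\Gamma_{-j}|=|\Gamma_j|$.

\subsection{Boundedly many directions}
Assume (a). Since $N$ is bounded, we may keep a single term in \eqref{eq:F}. So let $F=h^{-1/4}g$, where $g$ is a packet at a point $z_k\to z$. Bounded subsets of $\cS$ are precompact, so we may assume that the profiles converge to some $f$.

Fix $j$ and $R'\ge1$. By Lemma~\ref{lem:propagation}(b), the times with $d(\Phi_tz_k,z_k)>R'h^{1/2}$ contribute at most $C_T/R'$ to $\Gamma_j$. The other times form a set of measure $O(R'h^{1/2})$, on which $t=j\ell+o(1)$. For those times, Lemmas~\ref{lem:propagation}(a),(c) and \ref{lem:spread} give
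\[
 |\pair{e^{-itP}g}g|\le C\norm{A^j}^{-1/2}\bigl(1+h^{-1/2}|v_1(t)|\bigr)^{-2}+o(1).
\]
Here $v_1(t)$ is the first normal coordinate of the base point of $\Phi_tz_k$, and $v_1'\ge\frac12$ near $j\ell$. Integrate in $t$, let $k\to\infty$, and then let $R'\to\infty$. This gives
\[
 \limsup_k|\Gamma_j|\le C\norm{A^j}^{-1/2}.
\]
Suppose that $\gamma$ is not stable. Then $\norm{A^j}\to\infty$ as $|j|\to\infty$, by the Jordan form and $\norm{A^{-j}}=\norm{A^j}$. This contradicts \eqref{eq:cesaro} for large $T$, and (a) follows.

\subsection{Many directions}
Assume (b), so that $h^{1/2}=o(\theta)$. Fix $j$ and $R'\ge1$. Let $D$ be the set of $\nu$ such that
\[
 d(\Phi_tz_\nu,z_{\nu'})\le R'h^{1/2}\quad\text{for some $\nu'$ and some $t$ with $|t-j\ell|\le\delta$}.
\]
By Lemma~\ref{lem:propagation}(b) and \eqref{eq:schur}, the indices $\nu\notin D$ contribute at most $C_T/R'$ to $\Gamma_j$. With \eqref{eq:partial}, this gives
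\begin{equation}\label{eq:GammaD}
 |\Gamma_j|\le C(\#D/N)^{1/2}+C_T/R'.
\end{equation}

To count $D$, take $\nu_1,\nu_2\in D$, with associated indices $\nu_1',\nu_2'$ and times $t_1,t_2$. All four points lie in a cap of radius $R\theta$ that converges to $z$. Hence $t_i=j\ell+o(1)$ and $t_1-t_2=O(\theta)$.

Subtract the two relations $\Phi_{t_i}z_{\nu_i}=z_{\nu_i'}+O(R'h^{1/2})$ in bundle coordinates near $z$, and use that the flow is $C^1$. Modulo the flow direction, we obtain
\begin{equation}\label{eq:linearized}
 A^j(\omega_{\nu_1}-\omega_{\nu_2})=\omega_{\nu_1'}-\omega_{\nu_2'}+o(\theta).
\end{equation}
Here both differences are regarded as elements of $V$, and the error is uniform in $\nu_1,\nu_2$.

If $A^jV\ne V$, then \eqref{eq:linearized} confines the points $\omega_\nu$, $\nu\in D$, to a slab of width $o(\theta)$. If $A^jV=V$, it confines them to a slab of width $C\theta/\norm{A^j|_V}+o(\theta)$.

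These points are $h^{1/2}$-separated in a cap of radius $R\theta$, and $h^{1/2}=o(\theta)$. So $\#D=o(N)$ in the first case. In the second case $\#D\le(C\norm{A^j|_V}^{-1}+o(1))N$. Insert this into \eqref{eq:GammaD}, let $k\to\infty$ and then $R'\to\infty$, and use $|\Gamma_j|=|\Gamma_{-j}|$:
\[
 \limsup_k|\Gamma_j|\le
 \begin{cases}0,&A^jV\ne V,\\
 C\max\bigl(\norm{A^j|_V},\norm{A^{-j}|_V}\bigr)^{-1/2},&A^jV=V.\end{cases}
\]
The integers $j$ with $A^jV=V$ form a subgroup $m\ZZ$. By \eqref{eq:cesaro}, $m\ne0$. If the powers of $A^m|_V$ were unbounded, the maximum above would tend to infinity with $|j|$, by the Jordan form. That again contradicts \eqref{eq:cesaro}. Thus $\gamma$ is refocusing, and Proposition~\ref{prop:returns} is proved.

\subsection{Assembly}
We can now prove the ``only if'' statements of Theorem~\ref{thm:main}.

Suppose that $u_k$ has maximal growth at $q$, and that $M$ does not have maximal growth at $\infty$. Then $\lambda_k^{-(n-1)/2}\norm{u_k}_\infty\to0$. So Theorem~\ref{thm:inverse} gives widths $w_k\le\lambda_k^{-1/2}$ with $[u_k]_{w_k}\ge c$. Since $[u]_w\lesssim w^{(n-1)/2}\norm u_\infty$, we have $\lambda_kw_k\to\infty$. A subsequence then satisfies (a) or (b) of Proposition~\ref{prop:returns}.

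Suppose instead that $u_k$ has maximal growth at some $p\in(2,q)$. On $[2,q]$, $\sigma$ is an affine function of $1/p$. So H\"older's inequality and \eqref{eq:sogge} give maximal growth at $p_0$. Proposition~\ref{prop:onescale} gives $[u_k]_{\lambda_k^{-1/2}}\ge c$, and Proposition~\ref{prop:returns}(a) applies.

\section{Sharpness of the geometric conditions}\label{sec:converse}
Maximal growth at $\infty$ implies maximal growth at $q$, by Bernstein's inequality $\norm u_\infty\lesssim\lambda^{n/q}\norm u_q$. It remains to construct clusters from a stable or refocusing closed geodesic $\gamma$. In the refocusing case we shift the parameter so that $s=0$. In the stable case we put $m=1$.

\smallskip\noindent\emph{Choice of the profile.}
Use the coordinates $(y,\eta)=(J(0),J'(0))$, and let $D_L(y,\eta)=(y/L,L\eta)$ for $L\ge1$. We claim that there is a compact set $\mathcal K\subset Sp(2n-2,\RR)$ with the following property. For each integer $H\ge2$ there is $L\ge1$ such that
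\begin{equation}\label{eq:compact}
 D_L^{-1}A^{mj}D_L\in\mathcal K\qquad(0\le j\le H).
\end{equation}
In the stable case take $L=1$. In the refocusing case $V=\{y=0\}$ is invariant under $A^m$, so
\[
 A^{mj}=\begin{pmatrix}B^{-j\,\top}&0\\C_j&B^j\end{pmatrix},\qquad
 D_L^{-1}A^{mj}D_L=\begin{pmatrix}B^{-j\,\top}&0\\L^{-2}C_j&B^j\end{pmatrix}.
\]
The matrices $B^{\pm j}$ are bounded. So it suffices to take $L^2\ge\max_{j\le H}\norm{C_j}$.

Let $f_0$ be the standard normalized Gaussian on $\RR^n$. Let $g$ be the packet at $(\gamma(0),\gamma'(0))$ with profile
\[
 \Mp(D_L)f_0=L^{\frac{n-1}2}f_0(v_1,Lv').
\]
Below, $h$ is small in terms of $H$ and $L$. The constants are independent of $H$, $L$ and $h$.

\smallskip\noindent\emph{A narrow spectral window.}
Two centered Gaussians are never orthogonal. So $|\pair{\Mp(B')f_0}{f_0}|$ is bounded below for $B'\in\mathcal K$. By \eqref{eq:compact} and Lemma~\ref{lem:propagation}(a),(c),
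\[
 |\pair{e^{-itP}g}g|\ge c\qquad\text{whenever }|t-jm\ell|\le h^{1/2},\quad0\le j\le H.
\]
Let $\nu$ be the spectral measure of $g$ for $P$, and put $T=Hm\ell$. We take $H$ so large that $T\ge1$. As in Wiener's lemma,
\[
 h^{1/2}\lesssim\frac1T\int_\RR e^{-|t|/T}|\widehat\nu(t)|^2dt
 =2\iint\frac{d\nu(\mu)\,d\nu(\mu')}{1+T^2(\mu-\mu')^2}
 \lesssim\sup_\mu\nu\bigl([\mu,\mu+T^{-1}]\bigr).
\]
So some interval $I=[\lambda,\lambda+T^{-1}]$ has $\nu(I)\gtrsim h^{1/2}$. The mass of $\nu$ outside $[(2h)^{-1},2h^{-1}]$ is $O(h^\infty)$, so $\lambda\asymp h^{-1}$.

The function $u=\nu(I)^{-1/2}\one_I(P)g$ is a cluster of width $1/T$. For $|t|\le1$ it satisfies
\begin{equation}\label{eq:persist}
 |\pair u{e^{-itP}g}|=\nu(I)^{-1/2}\Bigl|\int_Ie^{it\mu}d\nu(\mu)\Bigr|\gtrsim h^{1/4}.
\end{equation}

\smallskip\noindent\emph{The lower bound.}
Let $0\le t\le\delta L^{-2}$. Since $A_t=\mathrm{Id}+O(t)$, the matrices $D_L^{-1}A_tD_L$ are bounded. By Lemma~\ref{lem:propagation}(a), in normal coordinates at $\gamma(t)$,
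\[
 |e^{-itP}g|\le C_Kh^{-n/4}L^{\frac{n-1}2}\bigl(1+h^{-1/2}(|v_1|+L|v'|)\bigr)^{-K}+O(h^\infty).
\]
Put $\Omega_t(y)=(1+h^{-1/2}d(y,\gamma(t)))^{-2}$. For $2<p\le q$, H\"older's inequality and \eqref{eq:persist} give
\[
 h^{p/4}\lesssim\bigl(h^{n/2}L^{-(n-1)}\bigr)^{\frac p2-1}\int_M|u|^p\,\Omega_t .
\]
Integrate over $0\le t\le\delta L^{-2}$, using $\int\Omega_t(y)\,dt\lesssim h^{1/2}$. The result is
\begin{equation}\label{eq:lower}
 \norm u_p^p\gtrsim L^{(n-1)(\frac p2-1)-2}\,\lambda^{p\sigma(p)}.
\end{equation}
The exponent of $L$ vanishes exactly when $p=q$. So \eqref{eq:lower} is uniform in $H$ at $p=q$ in both cases. In the stable case $L=1$, and it is uniform for all $2<p\le q$. Letting $H\to\infty$, with $h\to0$ sufficiently fast, gives maximal growth. This completes the proof of Theorem~\ref{thm:main}.

\section{A torus that is extremal only at the endpoint}\label{sec:torus}
\begin{proof}[Proof of Theorem~\ref{thm:torus}]
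On $(\RR/2\pi\ZZ)\times(\RR/a\ZZ)$ consider the metric
\[
 \Omega(s)\,(ds^2+d\vartheta^2),\qquad\Omega(s)=1-\tfrac18(1-\cos s)^2 ,
\]
where $a>0$ is chosen below. The only critical points of $\Omega$ are a degenerate maximum $\Omega(0)=1$ and a nondegenerate minimum $\Omega(\pi)=\frac12$. Along a unit-speed geodesic, $c=\Omega\dot\vartheta$ is constant and $\Omega^2\dot s^2=\Omega-c^2$.

\smallskip\noindent\emph{No stable closed geodesic.}
The curvature vanishes along the geodesic $s=0$, and it is a negative constant along $s=\pi$. So neither is stable. The other geodesics with $c^2=\frac12$ are asymptotic to $s=\pi$ and are not closed.

Every remaining geodesic crosses $s=0$ transversally. For a fixed direction of crossing, the return map is
\[
 (\vartheta,c)\longmapsto(\vartheta+\Theta(c),c),\qquad\Theta(c)=\oint\frac{c\,|ds|}{\sqrt{\Omega(s)-c^2}},
\]
where the integral is over one period of the motion in $s$. The function $\Theta$ does not depend on $a$. It is real-analytic on each component of $\{|c|<1,\ c^2\ne\frac12\}$, and it is unbounded as $c^2\to\frac12$. So it has countably many critical values. None of them is zero, since $\Theta$ vanishes only at $c=0$ and $\Theta'(0)>0$.

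Choose $a$ so that no critical value lies in $a\mathbb Q$. A closed geodesic has $\Theta(c)\in a\mathbb Q$, and hence $\Theta'(c)\ne0$. Its linearized Poincar\'e map is then a nontrivial shear, so it is not stable.

\smallskip\noindent\emph{A refocusing closed geodesic.}
Choose $c$ with $\frac12<c^2<1$ and $\Theta(c)\in a\mathbb Q$. The corresponding geodesics are closed, and $s$ oscillates along them between two turning points. The normal component of the Killing field $\partial_\vartheta$ is a nontrivial periodic Jacobi field that vanishes at the turning points. Since $V$ is one-dimensional, these geodesics are refocusing.

\smallskip\noindent\emph{No maximal growth at $\infty$.}
Suppose that the loop directions at some point $x$ have positive measure. Then the real-analytic set $\exp_x^{-1}(x)\setminus\{0\}$ contains an arc. By Gauss's lemma, $|v|$ is constant on this arc. By analyticity, $\exp_x$ maps an entire circle $|v|=t$ to $x$.

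The resulting loops are all homotopic, and the reverse of any one of them is among them. So their class in $\ZZ^2$ is zero. But one of them runs along the geodesic $\vartheta=\text{const}$ and is not contractible. This contradiction and \cite{sz02,stz} exclude maximal growth at $\infty$, and hence at every $p>6$. Theorem~\ref{thm:main} finishes the proof.
\end{proof}

\section{Comparison, limitations and further questions}
The inverse statement of \cite{source} locates energy in a band of angular momenta, and it relies on the spherical Hankel expansion. Theorem~\ref{thm:inverse} locates energy in a single packet, and it needs no symmetry. It is weaker in one respect. We have not optimized $\beta$, and we do not obtain the sharp Besov summation exponent of \cite{source}. For Theorem~\ref{thm:main}, any positive $\beta$ suffices.

The converse half of Theorem~\ref{thm:main} produces clusters of shrinking width, as in the sup-norm theory of \cite{stz}. It does not produce eigenfunctions. Whether true eigenfunctions saturate \eqref{eq:sogge} depends also on the spacing and multiplicity of eigenvalues. We have also left the alternative of maximal growth at $\infty$ in its analytic form; see \cite{sz02,stz,sz16,galkowski} for its geometry.

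Our improvements carry no rate. It would be interesting to know whether quantitative hyperbolicity of the closed geodesics gives a logarithmic gain at $p=q$ without a sign condition on the curvature. Another natural problem is to prove \eqref{eq:inverse} for the spectral measure of an asymptotically conic manifold, where the tubes can be arbitrarily long.

\end{document}
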